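\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cale{{\cal E}}
\def\calf{{\cal F}}
\def\calj{{\cal J}}
\def\calk{{\cal K}}
\def\call{{\cal L}}
\def\calm{{\cal M}}
\def\calv{{\cal V}}

\title{Invertibility of Kolmogorov equations associated to jump Markov
processes and the Markov group conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the Kolmogorov equation of a time-homogeneous jump Markov
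process on a general state space can be solved in both directions of time:
this happens if and only if the jump rates are bounded. For a countable state
space this proves Kendall's Markov group conjecture of 1967. We then drop
homogeneity and all assumptions on the trajectories, and show that every
Markov process with invertible transition operators is piecewise
deterministic, with an explicit bound on the mean number of its random moves.
Finally we use backward stochastic differential equations to extend the first
result to non linear Kolmogorov equations and to Hamilton-Jacobi-Bellman
equations.
\end{abstract}

\section{Introduction}

This paper is about the Markov processes whose Kolmogorov equation can be
solved forward as well as backward in time. We prove the Markov group
conjecture, and we extend it to general state spaces, to processes that are
neither homogeneous nor of jump type, and to non linear equations.

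The setting is the following. Let $X$ be a pure jump Markov process on a
measurable space $K$, with rate measure $\nu(x,dy)$, jump rate function
$\lambda(x)=\nu(x,K)$ and generator
$\call\varphi(x)=\int_K(\varphi(y)-\varphi(x))\,\nu(x,dy)$.
Confortola and Fuhrman \cite{CF} solved equations of the form
\begin{equation}\label{nlkintro}
\partial_t v(t,x)+\call v(t,x)+f\big(x,v(t,x),v(t,\cdot)-v(t,x)\big)=0,
\qquad t\in[0,T],\ x\in K,
\end{equation}
with $v(T,\cdot)$ given, by means of backward stochastic differential
equations (BSDEs), and applied them to optimal control. They also allow the
data to depend on time. The assumption that they single out as their main
restriction is
\begin{equation}\label{bounded}
\Lambda:=\sup_{x\in K}\lambda(x)<\infty .
\end{equation}
Under \eqref{bounded}, and for bounded data, \eqref{nlkintro} is an ordinary
differential equation in the space of bounded functions. It therefore defines
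a flow: one may prescribe $v(0,\cdot)$ instead of $v(T,\cdot)$. The terminal
value problem can be treated without \eqref{bounded}; see \cite{CFJ} for
BSDEs, and \cite{GH} for control with unbounded rates. Our question is whether
the flow can survive as well.

When $K$ is countable and $f=0$ this is an old problem. The \emph{Markov group
conjecture}, which goes back to Kendall \cite{Ke} and Speakman \cite{Sp},
states that a strongly continuous Markov semigroup on $\ell^1$ which extends to
a group has a bounded generator. Partial results are given in \cite{Wi}, and
the conjecture is one of the three unsolved problems discussed by Kingman
\cite{Ki}. The closest and most recent contribution known to us is due to
Gl\"uck \cite{Gl}. He proved the conjecture for chains that split into finite
non-interacting components, by means of a non-explicit dimension-free estimate
for generators that are already known to be bounded.

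After the preliminaries of section \ref{sec-not}, we prove the conjecture in
section \ref{sec-lin}. Theorem \ref{main} applies to every homogeneous
transition function on a general state space such that $P_t(x,\{x\})\to1$ as
$t\to0$. Instantaneous states and returns after an explosion are allowed.
Only half of the invertibility is needed: \eqref{bounded} holds as soon as one
operator $P_T$ maps the bounded functions onto themselves. We also obtain
\begin{equation}\label{quantintro}
\tfrac12\log\|P_T^{-1}\|\ \le\ \Lambda T\ \le\
2400\,\big(1+\log\|P_T^{-1}\|\big)^3 .
\end{equation}

The idea of the proof is to compare a solution $v$ with its translate in time.
Both $Y_t=v(t,X_t)$ and $D_t=v(t+h,X_t)-v(t,X_t)$ are martingales, and each
time $X$ rests in one state for a time $h$ the process $Y$ moves by $D_t$.
If $X$ starts in a state that is left within time $h$, surjectivity lets us
choose a bounded $v$ for which $D_0$ is not small. The energy estimate for $Y$
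then forces $X$, with a probability that is bounded below, to spend almost all
of its time in still faster states. The same estimate, applied to those states,
shows that $X$ spends very little time in them.

In section \ref{sec-gen} we consider an arbitrary transition function
$P_{s,t}$ on a standard Borel space. Translation in time is no longer
available and the argument is different. If the operators $P_{s,t}$ are
invertible on measures and $M=\|P_{0,T}^{-1}\|$, Theorem \ref{general} gives
\begin{equation}\label{genintro}
\E\sum_{k=1}^n\Big(1-\max_{y\in K}P_{t_{k-1},t_k}(X_{t_{k-1}},\{y\})\Big)
\le 16M^2\log(8M)
\end{equation}
for every partition of $[0,T]$. The bound depends neither on the partition nor
on the state space. We deduce that all the martingales of $X$ have finite
variation. By a theorem of Jacod and Skorokhod \cite{JS}, the process then
receives new randomness only at finitely many stopping times.

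In section \ref{sec-nl} we return to \eqref{nlkintro}, with $f$ Lipschitz as in
\cite{CF}. Using the associated BSDE we prove a dichotomy. Either
\eqref{bounded} holds and every bounded function is the initial value of a
bounded solution, or these initial values form a meagre set. In section
\ref{sec-control} we apply this to the value functions of a control problem.

Some ingredients are classical. The fact that a holding probability produces
regularity in time is familiar from the zero-two law \cite{OS}. Section
\ref{sec-gen} uses Doeblin's coupling inequality, and the BSDE computations
follow \cite{CF}. We leave open the optimal exponents in \eqref{quantintro} and
\eqref{genintro}, and the case of control problems whose laws are not dominated
by a single probability.

\section{Notation, preliminaries and standing assumptions}\label{sec-not}

\subsection{Kernels}

Throughout, $(K,\calk)$ is a measurable space whose diagonal belongs to
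$\calk\otimes\calk$. This covers countable sets and standard Borel spaces.
We write $B(K)$ for the bounded measurable real functions with the supremum
norm, and $\calm(K)$ for the finite signed measures with the total variation
norm, so that $\|\delta_x-\delta_y\|=2$ for $x\ne y$.

A bounded signed kernel $R$ acts on functions and on measures by
$$
R\varphi(x)=\int_K\varphi(y)\,R(x,dy),\qquad
\mu R(A)=\int_KR(x,A)\,\mu(dx).
$$
Both operators have norm $\|R\|=\sup_x\|R(x,\cdot)\|$, and with this norm the
bounded signed kernels form a Banach algebra. By the assumption on the
diagonal, the map $(x,y)\mapsto R(x,\{y\})$ is measurable.

\subsection{Homogeneous transition functions of jump type}

\begin{hypothesis}\label{hyp-jump}
$(P_t)_{t\ge0}$ is a family of probability kernels on $K$ such that
\begin{enumerate}
\item $P_0=I$ and $P_{t+s}=P_tP_s$ for $t,s\ge0$;
\item $p_t(x):=P_t(x,\{x\})\to1$ as $t\downarrow0$, for every $x\in K$.
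\end{enumerate}
\end{hypothesis}

We denote by $X$ the corresponding process, and by $\P^x$ its law when $X_0=x$.
In section \ref{sec-lin} only its finite-dimensional distributions are used.

Since $|P_{t+h}(x,A)-P_t(x,A)|\le1-p_h(x)$, the function $t\mapsto P_t(x,A)$ is
continuous. Moreover $p_{t+s}\ge p_tp_s$, and the usual subadditivity argument
(see \cite{Ch}, \S II.2) gives
$$
\lambda(x):=\lim_{t\downarrow0}\frac{1-p_t(x)}t\in[0,\infty],
\qquad p_t(x)\ge e^{-\lambda(x)t}\quad(t>0).
$$
We set $\Lambda=\sup_x\lambda(x)$. Note that
\begin{equation}\label{tv}
\|\delta_x-P_t(x,\cdot)\|=2\,(1-p_t(x)).
\end{equation}
If $\Lambda<\infty$ then $\|P_t-I\|\le2\Lambda t$. In this case
$P_t=e^{t\call}$, where $\call$ is the limit in norm of $(P_t-I)/t$. The
measure $\call(x,\cdot)$ has total mass $0$, gives mass $-\lambda(x)$ to $x$
and is nonnegative elsewhere. Hence
\begin{equation}\label{unif}
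\|\call\|=2\Lambda,\qquad \call=\Lambda(\Pi-I)
\quad\text{for a probability kernel }\Pi .
\end{equation}

The next lemma is a form of the well known zero-one law for semigroups.

\begin{lemma}\label{zeroone}
Let $h_j=2^{-j}\tau$ with $\tau>0$. If $p_{h_j}(x)\ge3/4$ for all $x\in K$ and
all $j\ge j_1$, then $\Lambda<\infty$.
\end{lemma}

\begin{proof}
By \eqref{tv}, $a_j:=\|P_{h_j}-I\|\le1/2$ for $j\ge j_1$. The identity
$2(P_h-I)=(P_{2h}-I)-(P_h-I)^2$ gives $2a_{j+1}\le a_j+a_{j+1}^2$, that is
$(1-a_{j+1})^2\ge1-a_j$. By induction
$p_{h_j}(x)\ge1-a_j\ge2^{-h_j/h_{j_1}}$. Letting $j\to\infty$ we obtain
$\lambda(x)\le(\log2)/h_{j_1}$.
\end{proof}

\section{The linear equation}\label{sec-lin}

In this section Hypothesis \ref{hyp-jump} is in force and $T>0$ is fixed.
We put $\tau=T/2$ and, for $j\ge0$,
$$
h_j=2^{-j}\tau,\qquad
F_j=\{x: p_{h_j}(x)\le3/4\},\qquad
S_j=\{x: p_{h_j}(x)\ge1/2\}.
$$
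One may think of $F_j$ as the fast states and of $S_j$ as the slow states on
the time scale $h_j$. It is important that the two sets can overlap.
We begin with a criterion that will also be used in section \ref{sec-nl}.

\begin{proposition}\label{criterion}
Suppose that there are constants $C,c>0$ and $j_0$ with the following property.
For every $j\ge j_0$ and $x\in F_j$, writing $h=h_j$, there exist functions
$v(t,\cdot)\in B(K)$, $t\in[0,T+h]$, such that the processes
$$
Y_t=v(t,X_t),\qquad D_t=v(t+h,X_t)-v(t,X_t),\qquad t\in[0,T],
$$
satisfy, for every $r\in[0,h)$ and with $t_n=r+nh$, $0\le n\le2^j$:
\begin{itemize}
\item[(i)] $|v|\le C$;
\item[(ii)] $\sum_{n<2^j}\E^x|Y_{t_{n+1}}-Y_{t_n}|^2\le C$;
\item[(iii)] $\E^x|D_{t_\sigma}|^2\ge c$ for every stopping time
$\sigma\le2^j$ of the chain $(X_{t_n})$.
\end{itemize}
Then $\Lambda<\infty$.
\end{proposition}

\begin{proof}
Fix an integer $k\ge4C/c$ and put $\eta=\min\{1,c/(8C^2)\}$.
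Let $j\ge j_0$, and let $V^{j,r}$ be the number of indices $n<2^j$ such that
$X_{t_n}\in S_j$.

\medskip\noindent{\em Step 1. We claim that}
\begin{equation}\label{escape}
\P^x(V^{j,r}<k)\ge\eta,\qquad x\in F_j,\ r\in[0,h_j).
\end{equation}
On the event $\{X_{t_{n+1}}=X_{t_n}\}$ we have $Y_{t_{n+1}}-Y_{t_n}=D_{t_n}$.
Given $X_{t_n}$, this event has probability $p_{h_j}(X_{t_n})$, which is at
least $1/2$ on $S_j$. So (ii) implies
$$
\E^x\sum_{n<2^j}1_{S_j}(X_{t_n})\,|D_{t_n}|^2\le2C .
$$
Let $\sigma_i$ be the index of the $i$-th visit to $S_j$ if $V^{j,r}\ge i$, and
$\sigma_i=2^j$ otherwise. By the last inequality there is $i\in\{1,\dots,k\}$
such that
$$
\E^x\big[|D_{t_{\sigma_i}}|^2\,1_{\{V^{j,r}\ge i\}}\big]\le2C/k\le c/2 .
$$
Since $|D|\le2C$, condition (iii) gives
$c\le c/2+4C^2\,\P^x(V^{j,r}<i)$, and \eqref{escape} follows.

\medskip\noindent{\em Step 2. We claim that the set $B_j=F_j\cap S_j$
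satisfies}
\begin{equation}\label{green}
\int_0^\tau P_t(z,B_j)\,dt\le\frac{k\,h_j}\eta,\qquad z\in K .
\end{equation}
Fix $r$, and let $W$ be the number of indices $n<2^j$ with $X_{t_n}\in B_j$.
The chain $(X_{t_n})$ is homogeneous, with kernel $P_{h_j}$. Apply the strong
Markov property at a visit to $B_j$, together with \eqref{escape} for $r=0$.
With conditional probability at least $\eta$, fewer than $k$ visits to $B_j$
occur from that time on. Using this at the visits number $1,k+1,2k+1,\dots$
we get $\P^z(W>mk)\le(1-\eta)^m$ for $m\ge 1$. Therefore
$$
\sum_{n<2^j}P_{r+nh_j}(z,B_j)=\E^zW\le k/\eta .
$$
Integration over $r\in[0,h_j)$ gives \eqref{green}.

\medskip\noindent{\em Step 3. We claim that}
\begin{equation}\label{fasttime}
\int_0^\tau P_t(z,K\setminus S_j)\,dt\le\frac{k\,h_j}\eta,\qquad z\in K .
\end{equation}
Let $y\notin S_j$. Then $y\in F_j$, and since $p_t(y)\to1$ there is a largest
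$i\ge j$ such that $y\in F_i$. For this index
$p_{h_i}(y)\ge p_{h_{i+1}}(y)^2>9/16$. Hence $y\in B_i$, and $i>j$.
We have shown that $K\setminus S_j\subset\bigcup_{i>j}B_i$. As
$\sum_{i>j}h_i=h_j$, \eqref{fasttime} follows from \eqref{green}.

\medskip\noindent{\em Step 4.}
Suppose that $F_j$ contains a point $x$. By \eqref{escape},
$\E^x[2^j-V^{j,r}]\ge\eta\,(2^j-k)$. Integrating over $r$ we obtain
$$
\int_0^\tau P_t(x,K\setminus S_j)\,dt\ge\eta\,(2^j-k)\,h_j .
$$
Comparison with \eqref{fasttime} gives $2^j\le k(1+\eta^{-2})$. So $F_j$ is
empty for all large $j$, and Lemma \ref{zeroone} applies.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{main}
Suppose that Hypothesis \ref{hyp-jump} holds and let $T>0$. The following
conditions are equivalent.
\begin{enumerate}
\item $\Lambda<\infty$.
\item $P_T$ is a bijection of $B(K)$ and of $\calm(K)$.
\item $P_T$ maps $B(K)$ onto $B(K)$.
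\item There is $m>0$ such that $\|\mu P_T\|\ge m\|\mu\|$ for all
$\mu\in\calm(K)$.
\end{enumerate}
\end{theorem}

\begin{proof}
If 1 holds, the kernel $e^{-T\call}$ is the inverse of $P_T$, which gives 2.
Clearly 2 implies 3. If 3 holds, the open mapping theorem yields $m>0$ such
that every $\varphi$ with $\|\varphi\|\le1$ is of the form $P_Tg$ with
$\|g\|\le1/m$. Then $\int\varphi\,d\mu=\int g\,d(\mu P_T)\le\|\mu P_T\|/m$,
which gives 4.

Assume 4. We check the assumptions of Proposition \ref{criterion}.
Let $x\in F_j$ and $h=h_j$. By \eqref{tv} the measure
$\mu=\delta_x-P_h(x,\cdot)$ has norm at least $1/2$, so $\|\mu P_T\|\ge m/2$.
By the Hahn decomposition there is $g\in B(K)$ such that
$$
\|g\|\le1,\qquad P_Tg(x)-P_{T+h}g(x)\ge m/2 .
$$
Set $v(t,\cdot)=P_{T+h-t}\,g$, so that $|v|\le1$. Then
$$
Y_t=P_{T-t}(P_hg)(X_t),\qquad D_t=P_{T-t}(g-P_hg)(X_t)
$$
are martingales on $[0,T]$ under $\P^x$. The increments of $Y$ are orthogonal,
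so (ii) holds with $C=1$. By optional stopping $\E^xD_{t_\sigma}=D_0\ge m/2$,
so (iii) holds with $c=m^2/4$. Hence $\Lambda<\infty$.
\end{proof}

\begin{corollary}[Markov group conjecture]
Let $(P_t)$ be a strongly continuous Markov semigroup on $\ell^1$. If $P_T$ is
bijective for some $T>0$, or merely injective with closed range, then the
generator of $(P_t)$ is bounded.
\end{corollary}

\begin{proof}
Here $K$ is countable and $\calm(K)=\ell^1$. Strong continuity gives
Hypothesis \ref{hyp-jump}, and the inverse mapping theorem gives condition 4.
The conclusion follows from \eqref{unif}.
\end{proof}

Once the rates are known to be bounded, they can be estimated in terms of the
inverse. For Markov semigroups this makes the estimate of \cite{Gl} explicit.

\begin{proposition}\label{quant}
Under the conditions of Theorem \ref{main}, let $M=\|P_T^{-1}\|$. Then
$$
\tfrac12\log M\le\Lambda T\le2400\,(1+\log M)^3 .
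$$
\end{proposition}

\begin{proof}
We may take $T=1$. The first inequality follows from
$\|e^{-\call}\|\le e^{2\Lambda}$. Put $\ell=1+\log M\ge1$. We may assume that
$\Lambda\ge4\ell$, so that $R:=\sqrt{\ell/\Lambda}\le1/2$. By \eqref{unif},
for complex $w$ with ${\rm Re}\,w>0$,
$$
\|e^{w\call}\|\le\exp\big(\Lambda(|w|-{\rm Re}\,w)\big)
\le\exp\Big(\frac{\Lambda\,({\rm Im}\,w)^2}{2\,{\rm Re}\,w}\Big).
$$
Hence $\|e^{z\call}\|\le M\|e^{(1+z)\call}\|\le Me^{\Lambda R^2}\le e^{2\ell}$
for $|z|\le R$.

Let $Q$ be the Taylor polynomial of $e^{z\call}$ at $0$ of degree
$n=\lceil2\ell\rceil\le3\ell$. By Cauchy's estimates, for $0\le t\le R/e$,
$$
\|Q(t)-P_t\|\le e^{2\ell}\sum_{i>n}e^{-i}\le1,
$$
and so $\|Q(t)\|\le2$. Markov's inequality states that a polynomial of degree
$n$ bounded by $1$ on an interval of length $a$ has derivative bounded by
$2n^2/a$ there. By duality it holds for vector-valued polynomials. Therefore
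$$
2\Lambda=\|Q'(0)\|\le4e\,n^2/R\le36e\,\ell^{3/2}\sqrt\Lambda ,
$$
that is $\Lambda\le(18e)^2\ell^3\le2400\,\ell^3$.
\end{proof}

\section{The linear equation for general Markov processes}\label{sec-gen}

In this section we assume neither homogeneity nor any continuity in time.
Every invertible deterministic flow now has invertible transition operators, so
the quantity to be bounded is the number of moves that are truly random.

\begin{hypothesis}\label{hyp-gen}
\begin{enumerate}
\item $K$ is a standard Borel space.
\item $P_{s,t}$, $0\le s\le t\le T$, are probability kernels on $K$ with
$P_{t,t}=I$ and $P_{s,t}P_{t,u}=P_{s,u}$.
\item Each map $\mu\mapsto\mu P_{s,t}$ is a bijection of $\calm(K)$.
\end{enumerate}
\end{hypothesis}

We set $M=\|P_{0,T}^{-1}\|\ge1$. Since
$P_{s,t}^{-1}=P_{t,T}P_{0,T}^{-1}P_{0,s}$, all the inverses have norm at most
$M$. Moreover $y\mapsto\delta_yP_{s,t}^{-1}$ is a signed kernel. Indeed the ball
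of radius $M$ in $\calm(K)$, with the $\sigma$-algebra generated by the
evaluations, is a standard Borel space. The map $\mu\mapsto\mu P_{s,t}$ is a
measurable injection of this ball into itself, so its inverse is measurable by
the Lusin-Souslin theorem (\cite{Kec}, \S15.A).

The probability of a random move between the times $s$ and $t$ is defined as
$$
r_{s,t}(x)=1-\max_{y\in K}P_{s,t}(x,\{y\}).
$$
It is measurable in $x$, because the largest atom is the limit of the largest
mass of a cell along a refining sequence of finite partitions that separates
points.

\begin{theorem}\label{general}
Suppose that Hypothesis \ref{hyp-gen} holds. Let $0\le t_0<\dots<t_n\le T$, and
let $X$ be a Markov process with transition function $P_{s,t}$ and arbitrary
law at time $t_0$. Then
$$
\rho:=\E\sum_{k=1}^nr_{t_{k-1},t_k}(X_{t_{k-1}})\le16M^2\log(8M).
$$
\end{theorem}

\begin{proof}
We write $X_k$, $P_{j,k}$, $r_k$ for $X_{t_k}$, $P_{t_j,t_k}$,
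$r_{t_{k-1},t_k}$, and we put $\calf_k=\sigma(X_0,\dots,X_k)$. We say that two
paths $\gamma,\gamma'$ \emph{separate} at step $k$ if
$\gamma'_{k-1}=\gamma_{k-1}$ and $\gamma'_k\ne\gamma_k$. For
$\gamma\in K^{n+1}$ and $0\le j\le n$ let
$$
G_j(\gamma)=\sum_{k=j+1}^nP_{j,k-1}(\gamma_j,\{\gamma_{k-1}\})\,
\big(1-P_{k-1,k}(\gamma_{k-1},\{\gamma_k\})\big),
\qquad G^*=\max_jG_j .
$$
Thus $G_j(\gamma)$ is the mean number of separations from the fixed path
$\gamma$ of a chain started at time $j$ in $\gamma_j$.

\medskip\noindent{\em Step 1. We claim that $\rho\le M\,\E\,G^*(X)$.}
A chain started at time $0$ in any point $z$ cannot separate from $\gamma$
before meeting it. The Markov property at the first meeting gives
$$
\sum_{k=1}^nP_{0,k-1}(z,\{\gamma_{k-1}\})\,
\big(1-P_{k-1,k}(\gamma_{k-1},\{\gamma_k\})\big)\le G^*(\gamma).
$$
The second factor in the sum is at least $r_k(\gamma_{k-1})$. For $y\in K$ put
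$\mu_k^y=\delta_yP_{k,n}^{-1}$, so that $\mu^y_k=\mu^y_0P_{0,k}$ and
$\|\mu_0^y\|\le M$. Integrating with respect to $|\mu_0^y|(dz)$ we obtain
\begin{equation}\label{pull}
\sum_{k=1}^n\mu^y_{k-1}(\{\gamma_{k-1}\})\,r_k(\gamma_{k-1})
\le M\,G^*(\gamma),\qquad y\in K,\ \gamma\in K^{n+1}.
\end{equation}
Next, $\int_K\mu_k^y\,P_{k,n}(x,dy)=\delta_x$, because the two sides have the
same image under the injective map $P_{k,n}$. Evaluating at $\{x\}$ we find
$$
\E\big[\mu_k^{X_n}(\{X_k\})\,\big|\,\calf_k\big]=1 .
$$
The claim follows by choosing $\gamma=X$, $y=X_n$ in \eqref{pull} and taking
expectations.

\medskip\noindent{\em Step 2. We claim that}
\begin{equation}\label{expmom}
\E\big[e^{G_j(X)/(2M)}\,\big|\,\calf_j\big]\le2,\qquad 0\le j\le n.
\end{equation}
Consider two independent chains started at time $k$ in different points $z,z'$.
By the coupling inequality, the probability that they do not meet up to time
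$n$ is at least
$$
\tfrac12\|(\delta_z-\delta_{z'})P_{k,n}\|\ge1/M .
$$
Now let $X'$ start at time $j$ in $X_j$ and then move independently of $X$.
Let $N$ be the number of separations of $X$ and $X'$. By the strong Markov
property of the pair, each separation is the last one with conditional
probability at least $1/M$. So, given $\calf_j$, $N$ is stochastically
dominated by a geometric variable on $\{1,2,\dots\}$ with parameter $p=1/M$.
With $\theta=p/2$ this yields
$$
\E[e^{\theta N}|\calf_j]\le\frac p{e^{-\theta}-1+p}\le\frac p{p-\theta}=2 .
$$
Since $G_j(X)=\E[N|\calf_n]$, \eqref{expmom} follows from Jensen's inequality.

\medskip\noindent{\em Step 3. We claim that
$\E\,G^*(X)\le4M\log(2+8\rho)$.}
Put $\pi_k=P_{k-1,k}(X_{k-1},\{X_k\})$. The definition of $G_k$ shows that
$G_{k-1}(X)\ge\pi_k\,G_k(X)$. Moreover
$\E[\pi_k|\calf_{k-1}]\ge(1-r_k(X_{k-1}))^2$, so that
$\E\sum_k(1-\pi_k)\le2\rho$.

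Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first $k\in(\sigma_i,n]$, if
there is one, such that $\pi_{\sigma_i+1}\cdots\pi_k<1/2$. Let $\calj$ be the
set of the indices obtained in this way. Then $\{j\in\calj\}\in\calf_j$.
If $\sigma_i$ is the last element of $\calj$ not exceeding $k$, we have
$G_k(X)\le2G_{\sigma_i}(X)$. Hence $G^*(X)\le2\max_{j\in\calj}G_j(X)$.
The sum of $1-\pi_k$ over $\sigma_i<k\le\sigma_{i+1}$ exceeds $1/2$, so
$\E\,\#\calj\le1+4\rho$. By Jensen's inequality and \eqref{expmom},
$$
\exp\Big(\frac{\E\,G^*(X)}{4M}\Big)
\le\E\sum_{j=0}^n1_{\{j\in\calj\}}\,e^{G_j(X)/(2M)}\le2\,(1+4\rho).
$$

\medskip\noindent{\em Step 4.}
Steps 1 and 3 give $\rho\le4M^2\log(2+8\rho)$. We apply the inequality
$\log u\le\log a+u/a-1$ with $a=64M^2$ and obtain
$\rho\le4M^2\log(64M^2)+\rho/2$. Since $\rho\le n$ is finite, the theorem
follows.
\end{proof}

\begin{corollary}\label{pdp}
Suppose that Hypothesis \ref{hyp-gen} holds. Let $(X_t)_{t\in[0,T]}$ be a
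Markov process with transition function $P_{s,t}$, and let $(\calf_t)_{t\ge0}$
be the usual augmentation of $\calf^0_t=\sigma(X_s,\,s\le t\wedge T)$.
Then every c\`adl\`ag $(\calf_t)$-martingale has paths of finite variation.

Moreover $X$ is piecewise deterministic, in the following sense: there are
stopping times $0=T_0\le T_1\le\dots$, increasing to $\infty$, such that for
all $t$ and $n$ the $\sigma$-algebras $\calf_t$ and $\calf_{T_n}$ coincide on
$\{T_n\le t<T_{n+1}\}$ up to null sets.
\end{corollary}

\begin{proof}
Let $0=t_0<\dots<t_n\le T$, let $\xi$ be a measurable function of
$X_{t_0},\dots,X_{t_n}$ with $|\xi|\le1$, and put $Y_t=\E[\xi|\calf_t^0]$.
By the Markov property $Y_{t_k}$ is a function of $X_{t_0},\dots,X_{t_k}$.
Given $\calf^0_{t_{k-1}}$, it therefore takes one value $y$ with probability at
least $1-r$, where $r=r_{t_{k-1},t_k}(X_{t_{k-1}})$. Both the conditional mean
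of $|Y_{t_k}-y|$ and the difference $|Y_{t_{k-1}}-y|$ are at most $2r$. Hence
\begin{equation}\label{variation}
\E\sum_k|Y_{t_k}-Y_{t_{k-1}}|\le64M^2\log(8M).
\end{equation}
The left-hand side increases when the partition is refined. So
\eqref{variation} holds for every partition and every cylindrical $\xi$ with
$|\xi|\le1$. By approximation in $L^1$ it holds for every
$\calf^0_T$-measurable $\xi$ with $|\xi|\le1$, and by taking right limits it
holds for the martingale $\E[\xi|\calf_t]$. Thus bounded c\`adl\`ag martingales
have integrable variation.

Every martingale is, up to its initial value, the sum of a locally bounded
local martingale and a process of finite variation (\cite{JSh}, I.4.17). This
proves the first statement. By the main theorem of \cite{JS}, a filtration has
the property in the second statement if and only if all its martingales have
locally finite variation.
\end{proof}

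For the non homogeneous jump processes of \cite{CF} the random moves are the
jumps.

\begin{corollary}
Let $X$ be a non explosive pure jump Markov process with rate measure
$\nu(t,x,dy)$, and suppose that $t\mapsto\nu(t,x,K)$ is integrable on $[0,T]$
for every $x$. If its transition function satisfies Hypothesis \ref{hyp-gen},
then for every starting time and state the mean number of jumps up to time $T$
is at most $16M^2\log(8M)$.
\end{corollary}

\begin{proof}
Given a partition, let $A_k$ be the event
$P_{t_{k-1},t_k}(X_{t_{k-1}},\{X_{t_{k-1}}\})\ge1/2$. On $A_k$ the largest atom
sits at the current state, so that
$$
\E\sum_k1_{A_k}1_{\{X_{t_k}\ne X_{t_{k-1}}\}}\le\rho .
$$
A trajectory visits finitely many states, and
$P_{s,t}(x,\{x\})\ge\exp(-\int_s^t\nu(u,x,K)\,du)$. So, for each trajectory,
when the mesh is small enough all the events $A_k$ occur and the sum equals the
number of jumps. We conclude by Fatou's lemma.
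\end{proof}

\begin{remark}
\begin{enumerate}
\item In contrast with Proposition \ref{quant}, the bound in Theorem
\ref{general} must grow at least linearly in $M$. Start a chain at one point of
a large finite set. At each of the times $1,\dots,n$, attach two unused states
to every state that the chain may occupy. Within each such triple let the chain
move to one of the other two states with equal probabilities, and keep all
remaining states fixed. Then $\rho=n/2$. The inverse of the $3\times3$ block has
entries $\pm1$, and the two attached states are fixed at all earlier times. So
pulling a point mass back through one step increases its norm by at most $2$,
and $M\le2n+1$.
\item In this section bijectivity cannot be replaced by condition 3 or 4 of
Theorem \ref{main}. Let the state be a continuous path on $(-\infty,0]$, and
let $P_t$ append a Brownian path of duration $t$ and shift time by $t$. The
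initial state is a function of the state at time $t$, so both conditions hold.
However $r_{s,t}\equiv1$ for $s<t$.
\end{enumerate}
\end{remark}

\section{Non linear Kolmogorov equations}\label{sec-nl}

We come back to equation \eqref{nlkintro}. We write $\|\cdot\|_x$ for the norm
of $L^2(K,\calk,\nu(x,dy))$.

\begin{hypothesis}\label{hyp-nl}
\begin{enumerate}
\item $\nu$ is a positive kernel on $K$ with $\nu(x,K)<\infty$ and
$\nu(x,\{x\})=0$ for every $x$. The pure jump Markov process $X$ with rate
measure $\nu$ is non explosive.
\item $f(x,y,z)$ is a real function, defined for $x\in K$, $y\in\R$ and
$z\in L^2(K,\calk,\nu(x,\cdot))$. For some $L>0$,
$$
|f(x,0,0)|\le L,\qquad
|f(x,y,z)-f(x,y',z')|\le L\,(|y-y'|+\|z-z'\|_x).
$$
\item For every bounded measurable $w:\R\times K\to\R$, the function
$f[w](t,x)=f(x,w(t,x),w(t,\cdot)-w(t,x))$ is measurable.
\end{enumerate}
\end{hypothesis}

We denote by $\P^{t,x}$ the law of $X$ started in $x$ at time $t$, by $T_n$ its
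jump times, and by
$$
q(ds\,dy)=\sum_n\delta_{(T_n,X_{T_n})}(ds\,dy)-\nu(X_{s-},dy)\,ds
$$
the compensated random measure (see \cite{J}). We have
$\P^{0,x}(T_1\le t<T_2)\le1-p_t(x)\le\P^{0,x}(T_1\le t)$, and both bounds are
$t\,\nu(x,K)+o(t)$. So Hypothesis \ref{hyp-jump} holds, with
$\lambda(x)=\nu(x,K)$.

\begin{definition}
A solution of \eqref{nlkintro} on $[a,b]$ is a bounded measurable function
$v:[a,b]\times K\to\R$ such that, with $\psi=f[v]$,
\begin{equation}\label{linear}
v(t,x)=v(b,x)+\int_t^b(\call v+\psi)(s,x)\,ds,\qquad t\in[a,b],\ x\in K .
\end{equation}
\end{definition}

For bounded rates the next lemma is essentially contained in \cite{CF}. We
give the proof in order to check that the rates play no role in it.

\begin{lemma}\label{wellposed}
Suppose that Hypothesis \ref{hyp-nl} holds and let $b-a\le2T$. For every
$g\in B(K)$ there is a unique solution $v$ on $[a,b]$ with $v(b,\cdot)=g$.
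Under $\P^{t,x}$ the processes $Y_s=v(s,X_s)$ and $Z_s(y)=v(s,y)-v(s,X_{s-})$
solve the BSDE
\begin{equation}\label{bsde}
Y_s+\int_s^b\!\!\int_KZ_u(y)\,q(du\,dy)=g(X_b)+\int_s^bf(X_u,Y_u,Z_u)\,du,
\qquad s\in[t,b].
\end{equation}
There is a constant $C_0$, depending only on $L$ and $T$, such that
\begin{equation}\label{apriori}
|v(t,x)|^2+\E^{t,x}\int_t^b\big(\|Z_s\|_{X_s}^2+|f(X_s,Y_s,Z_s)|^2\big)\,ds
\le C_0\,(1+\|g\|^2),
\end{equation}
and such that, for any two solutions $v,v'$ and any stopping time $\sigma$ with
values in $[t,b]$,
\begin{equation}\label{stability}
|(v-v')(t,x)|^2\le C_0\,\E^{t,x}|(v-v')(\sigma,X_\sigma)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let first $v$ be any bounded measurable function satisfying \eqref{linear},
where $\psi$ is measurable and $\psi^2/(1+\lambda)$ is bounded. The latter
condition holds for $\psi=f[w]$ whenever $w$ is bounded. Since $X$ has finitely
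many jumps in $[t,b]$, we have pathwise
$$
dY_s=-\psi(s,X_s)\,ds+\int_KZ_s(y)\,q(ds\,dy).
$$
For a solution this is \eqref{bsde}.

Put $\sigma_n=\sigma\wedge T_n$. Since
$\E^{t,x}\int_t^{\sigma_n}\lambda(X_s)\,ds\le n$, the integrals below are
finite, and stochastic integrals of bounded predictable integrands are
martingales up to $\sigma_n$. Let $\beta=1+6L^2$ and $e_s=e^{\beta(s-t)}$.
We apply the Ito formula to $e_sY_s^2$ and use
$2Y\psi\le6L^2Y^2+\psi^2/(6L^2)$. This gives
\begin{equation}\label{energy}
\begin{split}
&|v(t,x)|^2+\E^{t,x}\int_t^{\sigma_n}e_s\,(Y_s^2+\|Z_s\|^2_{X_s})\,ds\\
&\qquad\le\E^{t,x}\big[e_{\sigma_n}Y_{\sigma_n}^2\big]
+\frac1{6L^2}\,\E^{t,x}\int_t^{\sigma_n}e_s\,\psi(s,X_s)^2\,ds .
\end{split}
\end{equation}

{\em Estimates and uniqueness.} For a solution we have
$\psi^2\le3L^2(1+Y^2+\|Z\|^2)$, and for a difference of two solutions
$\psi^2\le2L^2(Y^2+\|Z\|^2)$. In both cases the terms in $Y$ and $Z$ are
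absorbed by the left-hand side of \eqref{energy}. Letting $n\to\infty$ we get
\eqref{apriori} and \eqref{stability}. The latter implies uniqueness.

{\em Existence.} Let $\calv$ be the space of bounded measurable functions $w$
on $[a,b]\times K$ for which
\begin{align*}
\|w\|_\calv^2=\sup_{t,x}\Big\{w(t,x)^2+\E^{t,x}\int_t^be^{\beta(s-t)}
\big(&w(s,X_s)^2\\
&+\|w(s,\cdot)-w(s,X_s)\|_{X_s}^2\big)\,ds\Big\}
\end{align*}
is finite. By Fatou's lemma $\calv$ is complete. For $w\in\calv$ let
$\psi=f[w]$ and
$$
v(t,x)=\E^{t,x}\Big[g(X_b)+\int_t^b\psi(s,X_s)\,ds\Big].
$$
Then $v$ is bounded and measurable. Conditioning on the first jump we find
$$
v(t,x)=e^{-\lambda(x)(b-t)}g(x)+\int_t^be^{-\lambda(x)(s-t)}
\Big(\psi(s,x)+\int_Kv(s,y)\,\nu(x,dy)\Big)\,ds,
$$
which is equivalent to \eqref{linear}. By \eqref{energy} we have $v\in\calv$.
Applied to differences, \eqref{energy} gives
$\|v-v'\|_\calv^2\le\frac13\|w-w'\|_\calv^2$. The fixed point of $w\mapsto v$
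is the required solution.
\end{proof}

The main result of this section concerns the opposite direction of time.

\begin{theorem}\label{nonlinear}
Suppose that Hypothesis \ref{hyp-nl} holds. Let $E\subset B(K)$ be the set of
the initial values $v(0,\cdot)$ of the solutions of \eqref{nlkintro} on
$[0,T]$.

If $\Lambda<\infty$, then $E=B(K)$ and each initial value determines the
solution. If $\Lambda=\infty$, then $E$ is meagre in $B(K)$.
\end{theorem}

\begin{proof}
If $\Lambda<\infty$, the map $\varphi\mapsto\call\varphi+f[\varphi]$ is
Lipschitz on $B(K)$, and the first statement follows from the Cauchy-Lipschitz
theorem.

Suppose that $E$ is not meagre. We prove that $\Lambda<\infty$. For an integer
$\kappa$, let $E_\kappa$ be the set of the initial values of solutions with
$|v|\le\kappa$. For some $\kappa$ the closure of $E_\kappa$ contains a closed
ball, with centre $\varphi_0$ and radius $\varepsilon>0$. Below, $C_1$ denotes
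constants that depend only on $L,T,\kappa$.

We use the notation of section \ref{sec-lin}. Let $x\in F_j$ and $h=h_j$.
Choose $\varphi^+,\varphi^-\in E_\kappa$ such that
$$
\|\varphi^\pm-(\varphi_0\pm\varepsilon1_{\{x\}})\|\le\varepsilon/16 .
$$
Then
$$
(I-P_h)(\varphi^+-\varphi^-)(x)\ge2\varepsilon\,(1-p_h(x))-\varepsilon/4
\ge\varepsilon/4 .
$$
By Lemma \ref{wellposed} the corresponding solutions $v^\pm$ extend to
$[-h,T]$, and they are bounded there by $C_1$. Taking expectations in
\eqref{bsde} on $[-h,0]$, and using \eqref{apriori} and the Cauchy-Schwarz
inequality, we get
$$
|v^\pm(-h,x)-P_h\varphi^\pm(x)|\le C_1\sqrt h .
$$
Choose $j_0$ such that the right-hand side is at most $\varepsilon/16$ for
$j\ge j_0$. Then the two numbers $v^\pm(0,x)-v^\pm(-h,x)$ differ by at least
$\varepsilon/8$, and one of them has modulus at least $\varepsilon/16$.
Translating that solution in time, we obtain a solution $v$ on $[0,T+h]$ with
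$$
|v|\le C_1,\qquad |v(h,x)-v(0,x)|\ge\varepsilon/16 .
$$

This function satisfies condition (i) of Proposition \ref{criterion}.
By \eqref{bsde} and \eqref{apriori},
$$
\sum_{n<2^j}\E^{0,x}|Y_{t_{n+1}}-Y_{t_n}|^2
\le2\,\E^{0,x}\int_0^T\big(\|Z_s\|^2_{X_s}+h\,|f(X_s,Y_s,Z_s)|^2\big)\,ds
\le C_1,
$$
which is (ii). Finally, both $v(t,y)$ and $v(t+h,y)$ are solutions on $[0,T]$.
So \eqref{stability} gives (iii) with $c=\varepsilon^2/(256\,C_0)$. None of the
constants depends on $j$ or $x$, and therefore $\Lambda<\infty$.
\end{proof}

\section{Optimal control}\label{sec-control}

\subsection{The control problem}

We consider the problem of \cite{CF}, in which the controller multiplies the
rate measure by a density. The data do not depend on time, and the rates may be
unbounded.

\begin{hypothesis}\label{hyp-control}
\begin{enumerate}
\item $\nu$ satisfies Hypothesis \ref{hyp-nl}-1, and the action space $U$ is
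countable.
\item The running cost $l:K\times U\to\R$ is measurable and $|l|\le L$.
\item $r:K\times K\times U\to[0,\infty)$ is bounded and measurable, and
$\|r(x,\cdot,u)-1\|_x\le L$ for all $x\in K$, $u\in U$.
\end{enumerate}
\end{hypothesis}

An admissible control is a predictable process $(u_s)_{s\in[0,T]}$ with values
in $U$. Let $\cale$ be the nonnegative solution of
$$
\cale_t=1+\int_0^t\!\!\int_K\cale_{s-}\,\big(r(X_{s-},y,u_s)-1\big)\,q(ds\,dy).
$$
We have $d\langle\cale\rangle_s\le L^2\cale_{s-}^2\,ds$. By localization and
Gronwall's lemma, $\cale$ is a square integrable martingale under $\P^{0,x}$.
Under the probability $\P_u^x=\cale_T\,\P^{0,x}$ the jumps of $X$ have
compensator $r(X_{s-},y,u_s)\,\nu(X_{s-},dy)\,ds$ (see \cite{J}). For a
terminal cost $g\in B(K)$, the cost and the value function are
$$
J_g(x,u)=\E^x_u\Big[\int_0^Tl(X_s,u_s)\,ds+g(X_T)\Big],\qquad
V_g(x)=\inf_uJ_g(x,u).
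$$

\subsection{The set of value functions}

\begin{theorem}
Suppose that Hypothesis \ref{hyp-control} holds. If the jump rates are bounded,
then $g\mapsto V_g$ is a bijection of $B(K)$. Otherwise the value functions
$V_g$, $g\in B(K)$, form a meagre subset of $B(K)$.
\end{theorem}

\begin{proof}
Put
$$
H(x,z,u)=l(x,u)+\int_Kz(y)\,\big(r(x,y,u)-1\big)\,\nu(x,dy),\qquad
f(x,z)=\inf_{u\in U}H(x,z,u).
$$
The hamiltonian $f$ satisfies Hypothesis \ref{hyp-nl}, by the Cauchy-Schwarz
inequality and because $U$ is countable. Let $v$ be the solution of
\eqref{nlkintro} on $[0,T]$ with $v(T,\cdot)=g$. In view of Theorem
\ref{nonlinear}, it is enough to show that $v(0,\cdot)=V_g$.

By \eqref{apriori} the martingale $N_t=\int_0^t\int_KZ_s(y)\,q(ds\,dy)$ is
square integrable. Hence
$$
\E^x_uN_T=\E^{0,x}\langle\cale,N\rangle_T
=\E_u^x\int_0^T\!\!\int_KZ_s(y)\,\big(r(X_s,y,u_s)-1\big)\,\nu(X_s,dy)\,ds .
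$$
Taking the $\P^x_u$-expectation in \eqref{bsde} we obtain
$$
v(0,x)=J_g(x,u)+\E_u^x\int_0^T\big(f(X_s,Z_s)-H(X_s,Z_s,u_s)\big)\,ds .
$$
The integrand is nonpositive, so $v(0,x)\le V_g(x)$. Given $\varepsilon>0$, let
$u_s$ be the first action, in a fixed enumeration of $U$, such that
$H(X_{s-},Z_s,u_s)\le f(X_{s-},Z_s)+\varepsilon$. This control is predictable
and satisfies $J_g(x,u)\le v(0,x)+\varepsilon T$. Therefore $v(0,x)=V_g(x)$.
\end{proof}

\end{document}
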